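\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\FR}{\mathrm{FR}}
\newcommand{\act}{\curvearrowright}

\begin{document}

\title[Generic weak containment rigidity]{Weak containment rigidity is generic for actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in the uniform topology, the generic free probability measure preserving action of a non-abelian free group of finite rank is weakly mixing, strongly ergodic, and a factor of every strongly ergodic action that weakly contains it. Consequently, the generic free weak equivalence class contains a canonical action, which is a factor of all the others and whose isomorphism class is comeager in the class.

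We also show that every free strongly ergodic action of such a group is orbit equivalent to an action with this rigidity property, and that every strongly ergodic action of a free group, a surface group or a closed hyperbolic $3$-manifold group is a factor of one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\act^{\alpha}(X,\mu)$ and $\Gamma\act^{\beta}(Y,\nu)$ be probability measure preserving (p.m.p.) actions of a countable group. Following Kechris \cite{Ke10}, we write $\alpha\prec\beta$, and say that $\alpha$ is {\it weakly contained} in $\beta$, when every finite array of numbers $\mu(\gamma A_i\cap A_j)$, with $\{A_i\}$ a finite partition of $X$, can be approximated by arrays $\nu(\gamma B_i\cap B_j)$ coming from partitions of $Y$. Two actions are {\it weakly equivalent} when each weakly contains the other.

Every factor of $\beta$ is weakly contained in $\beta$. Ioana and Tucker-Drob \cite{ITD16} proved the converse for distal $\alpha$ and strongly ergodic $\beta$. We give their conclusion a name.

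\begin{definition}
A strongly ergodic action is {\it weak containment rigid}, or {\it wc-rigid}, if it is a factor of every strongly ergodic action that weakly contains it.
\end{definition}

The purpose of this paper is to show that for free groups this property is typical. Fix $2\leq r<\infty$, a basis $a_1,\dots,a_r$ of $\F_r$, and an atomless standard probability space $(X,\mu)$. Let $\FR$ be the set of essentially free p.m.p.\ actions of $\F_r$ on $(X,\mu)$. The {\it uniform topology} on $\FR$ is given by the complete metric
$$d(\alpha,\alpha')=\max_i\mu(\{x\mid \alpha(a_i)x\neq\alpha'(a_i)x\}).$$

\begin{theorem}\label{main}
There is an isomorphism invariant set $\mathcal G\subset\FR$, which is a dense $G_\delta$ in the uniform topology, such that every $\alpha\in\mathcal G$ is weakly mixing and wc-rigid.

Moreover, if $\alpha,\alpha'\in\mathcal G$ and $\alpha\prec\alpha'$, then $\alpha$ and $\alpha'$ are isomorphic.
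\end{theorem}

We first describe the background to this result and the idea of its proof.

A weak equivalence class records only approximate, finite information, and one would like to know how much of an action can be recovered from it. For infinite amenable groups all free actions are weakly equivalent. For an arbitrary infinite group, every free action weakly contains the Bernoulli shift \cite{AW13}, and the actions in any free weak equivalence class cannot be classified by countable structures \cite{TD15}. See \cite{BK20} for a survey.

On the positive side, Ab\'ert and Elek \cite{AE12} proved that finite actions are wc-rigid. Ioana and Tucker-Drob extended this to strongly ergodic distal actions. Ibarluc\'ia and Tsankov \cite{IT21} then showed that two weakly equivalent, strongly ergodic distal actions are isomorphic. All of these theorems rest on compactness in the Furstenberg--Zimmer tower, and say nothing about weakly mixing actions. In view of the results of \cite{AW13,TD15}, it was suggested in \cite{ITD16} that the distal theorem is probably optimal. Theorem \ref{main} shows that for free groups it is far from optimal: the generic action has no non-trivial distal factor, and yet the whole action is remembered.

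The proof replaces compactness by a counting argument. Suppose that $\alpha\prec\beta$, and choose almost equivariant maps $\theta_n:Y\to X$. If no subsequence converges, then the pairs $(\theta_m,\theta_n)$ accumulate at non-diagonal ergodic self-joinings of $\alpha$. If $\alpha$ has very few self-joinings, the $\theta_n$ are thereby forced to be almost pairwise independent. Now suppose that $\alpha$, although strongly ergodic, has a tiny almost invariant set $A$. The union of about $1/(2\mu(A))$ of the sets $\theta_n^{-1}(A)$ is then a large almost invariant subset of $Y$, which is impossible. Thus it is the {\it failure} of spectral gap that produces rigidity. For a free group, both hypotheses can be arranged by an arbitrarily small change of the generators.

We recall the terms used here. An action is {\it strongly ergodic} if $\mu(A_k)(1-\mu(A_k))\to0$ for every {\it asymptotically invariant} sequence of sets, that is, whenever $\mu(\gamma A_k\triangle A_k)\to 0$ for all $\gamma$. It has {\it spectral gap} if its Koopman representation on $L^2_0(X)=L^2(X)\ominus\mathbb C1$ has no almost invariant vectors. An {\it $I$-sequence} is a sequence of non-null sets with
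$$\mu(A_k)\to 0\qquad\text{and}\qquad \mu(\gamma A_k\triangle A_k)/\mu(A_k)\to 0\quad\text{for all }\gamma\in\Gamma.$$
Strongly ergodic actions of free groups can have $I$-sequences \cite{Sc81,HK05}. A {\it self-joining} of $\alpha$ is an $(\alpha\times\alpha)$-invariant probability measure on $X\times X$ with both marginals equal to $\mu$. We write $\Delta$ for the diagonal one. We say that an action on an atomless space has {\it minimal self-joinings} if every self-joining is a convex combination of $\Delta$ and $\mu\otimes\mu$. This is the two-fold version of Rudolph's notion \cite{Ru79}, in the form suited to groups with trivial center.

The argument above gives a criterion that is valid for all groups.

\begin{theorem}\label{criterion}
Let $\Gamma\act^\alpha(X,\mu)$ be a strongly ergodic action of a countable group. Assume that $\alpha$ has an $I$-sequence $(A_k)$ such that $\lambda(A_k\times A_k)\leq\mu(A_k)^2$ for all $k$ and all ergodic self-joinings $\lambda\neq\Delta$. Then $\alpha$ is wc-rigid.
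\end{theorem}

We turn to consequences of these two theorems and of their proofs. By \cite{AE11,TD15}, the weak equivalence classes of free actions of $\F_r$ form a compact metrizable space $\mathcal W$. Each class is also a Polish subspace of $\FR$ in the usual {\it weak topology}, in which $\alpha_n\to\alpha$ means that $\mu(\alpha_n(\gamma)A\triangle\alpha(\gamma)A)\to0$ for all $\gamma$ and $A$.

\begin{corollary}\label{classes}
For a comeager set of $\mathfrak c\in\mathcal W$, there is an action $\alpha\in\mathfrak c$ that is a factor of every action in $\mathfrak c$. This action is unique up to isomorphism, it is weakly mixing and wc-rigid, and its isomorphism class is comeager in $\mathfrak c$ for the weak topology.
\end{corollary}

So the unclassifiably many actions found in \cite{TD15} fill only a meager part of a typical class. For infinite amenable groups, in contrast, every isomorphism class of free actions is meager \cite{FW04}.

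Next, rigidity places no restriction on the orbit equivalence relation beyond strong ergodicity.

\begin{theorem}\label{oe}
Every free strongly ergodic action of $\F_r$ has the same orbits as a free, weakly mixing, wc-rigid action of $\F_r$.
\end{theorem}

Nor does it place any restriction on factors. Here we can treat more groups. Say that $\Gamma$ satisfies $(*)$ if it is a double HNN extension
$$\Gamma=\langle\Lambda,a,b\mid aca^{-1}=\varphi(c)\ \ (c\in C),\ \ bdb^{-1}=\psi(d)\ \ (d\in D)\rangle$$
and there are $g,h\in\Gamma$ for which the natural map $D*\F(g,h)\to\Gamma$ is injective. Examples are the free products $\F_2*\Lambda$, including all countable non-abelian free groups, and the fundamental groups of closed orientable surfaces of genus at least two. Every lattice in $PSL_2(\mathbb R)$, and the fundamental group of every closed hyperbolic $3$-manifold, has a finite index subgroup satisfying $(*)$. We check this in Section \ref{proofs}.

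\begin{theorem}\label{universal}
Let $\Gamma$ be a countable group with a finite index subgroup satisfying $(*)$. Then every strongly ergodic action $\sigma$ of $\Gamma$ is a factor of a free wc-rigid action $\alpha$.

If $\Gamma$ itself satisfies $(*)$ and $\sigma$ is weakly mixing, then $\alpha$ can be chosen weakly mixing.
\end{theorem}

In particular, every action weakly equivalent to $\alpha$ has $\sigma$ as a factor. For these groups, therefore, any strongly ergodic action, even a Bernoulli shift, is remembered by some weak equivalence class.

Finally, some failure of spectral gap is necessary for rigidity. This gives a complete answer among the actions of $\F_r$ with minimal self-joinings.

\begin{theorem}\label{sharp}
Let $\alpha\in\FR$ be strongly ergodic.
\begin{enumerate}
\item If $\alpha\times\alpha$ has spectral gap, then $\alpha$ is not wc-rigid.
\item If $\alpha$ has minimal self-joinings and $\alpha\times\alpha$ does not have spectral gap, then $\alpha$ is wc-rigid.
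\end{enumerate}
\end{theorem}

Thus a Bernoulli shift of $\F_r$ is not wc-rigid, although it is a factor of one wc-rigid action and is orbit equivalent to another. We do not characterize wc-rigidity for arbitrary actions.

The strategy of extracting a convergent subsequence from almost equivariant maps comes from \cite{ITD16}. Our source of actions with few self-joinings is Chacon's transformation \cite{JRS80}. Theorem \ref{oe} uses the ergodic generators of Miller and Tserunyan \cite{MT17}; see \cite{Wr26} for a recent strengthening of their theorem. The coding in Lemma \ref{code} is a variant of the Ornstein--Weiss map \cite{OW87}, which was used in a similar way by Bowen \cite{Bo16}. Density results for ergodic weak equivalence classes of free groups, related to Lemma \ref{dense}, appear in \cite{Bu15,BT18}.

\section{Proofs}\label{proofs}

All groups are countable, all probability spaces are standard, and null sets are ignored. We use the following standard facts. Strong ergodicity depends only on the orbits of an action, and passes to weakly contained actions. In a strongly ergodic action, a uniformly bounded, asymptotically invariant sequence of functions is asymptotically constant in $L^2$. By a theorem of Jones and Schmidt \cite{JS87}, an ergodic action that is not strongly ergodic has asymptotically invariant sets of any prescribed measure in $(0,1)$.

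A sequence of measure preserving maps $\theta_n:Y\to X$ is {\it asymptotically equivariant} if $\nu(\theta_n^{-1}(\gamma A)\triangle\gamma\theta_n^{-1}(A))\to0$ for all $\gamma$ and all measurable $A\subset X$. For actions on atomless spaces, such a sequence exists if and only if $\alpha\prec\beta$; see \cite[Proposition 10.1]{Ke10} and \cite[Lemma 2.2]{ITD16}. An ergodic action that weakly contains an atomless action is itself atomless.

Fix a compact metric $\rho$ on $X$ inducing its Borel structure. Let $J$ be the weak$^*$ compact set of probability measures on $X\times X$ with both marginals $\mu$. Since the marginals are fixed, convergence in $J$ is the same as convergence on every measurable rectangle.

\begin{lemma}\label{alternative}
Let $\Gamma\act^\alpha(X,\mu)$ be an action, let $\Gamma\act^\beta(Y,\nu)$ be strongly ergodic, and let $\theta_n:Y\to X$ be asymptotically equivariant. Put $\lambda_{m,n}=(\theta_m,\theta_n)_*\nu$. If $\alpha$ is not a factor of $\beta$, then, after passing to a subsequence, every accumulation point of $\lambda_{m,n}$, as $m,n\to\infty$ with $m\neq n$, is an ergodic self-joining of $\alpha$ different from $\Delta$.
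\end{lemma}

{\it Proof.} The metric $\int\rho(\theta(y),\theta'(y))\,d\nu(y)$ on measure preserving maps is complete. Convergence to $\theta$ in this metric implies $\nu(\theta_n^{-1}(A)\triangle\theta^{-1}(A))\to0$ for all $A$ \cite[Lemma 2.3]{ITD16}. A Cauchy subsequence of $(\theta_n)$ would therefore converge to a factor map. Hence $\{\theta_n\}$ is not totally bounded, and we may assume that $\int\rho\,d\lambda_{m,n}\geq\varepsilon_0>0$ for all $m\neq n$.

Let $\lambda=\lim_j\lambda_{m_j,n_j}$ be an accumulation point. Then $\int\rho\,d\lambda\geq\varepsilon_0$, so $\lambda\neq\Delta$. Asymptotic equivariance gives $\lambda(\gamma A\times\gamma B)=\lambda(A\times B)$, so $\lambda$ is a self-joining.

Let $E\subset X\times X$ be invariant and let $\varepsilon>0$. Choose a finite union of rectangles $E'$ with $\lambda(E\triangle E')<\varepsilon$, and put $B_j=(\theta_{m_j},\theta_{n_j})^{-1}(E')$. Then $\nu(B_j)\to\lambda(E')$, and $\nu(\gamma B_j\triangle B_j)\to\lambda(\gamma E'\triangle E')<2\varepsilon$ for every $\gamma$. A diagonal argument produces asymptotically invariant subsets of $Y$ whose measures tend to $\lambda(E)$. Thus $\lambda(E)\in\{0,1\}$. \hfill$\blacksquare$

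\medskip
{\it Proof of Theorem \ref{criterion}.} Since $\alpha$ is ergodic and $0<\mu(A_k)\to0$, the space $X$ is atomless. Suppose that $\alpha$ is weakly contained in a strongly ergodic action $\beta$ but is not a factor of it. Take $(\theta_n)$ as in Lemma \ref{alternative}. By the hypothesis and the compactness of $J$, for each $k$ we have
$$\limsup_{m,n\to\infty,\ m\neq n}\nu\big(\theta_m^{-1}(A_k)\cap\theta_n^{-1}(A_k)\big)\leq\mu(A_k)^2.$$
Put $N_k=\lfloor 1/(2\mu(A_k))\rfloor$ and $B_{k,n}=\bigcup_{j=1}^{N_k}\theta_{n+j}^{-1}(A_k)$. Then $\nu(B_{k,n})\leq\frac12$. Inclusion-exclusion gives
$$\liminf_n\nu(B_{k,n})\geq N_k\mu(A_k)-\tfrac12N_k^2\mu(A_k)^2,$$
and the right side tends to $\frac38$ as $k\to\infty$. On the other hand, for every $\gamma\in\Gamma$,
$$\limsup_n\nu(\gamma B_{k,n}\triangle B_{k,n})\leq N_k\,\mu(\gamma A_k\triangle A_k)\leq\frac{\mu(\gamma A_k\triangle A_k)}{2\mu(A_k)},$$
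which tends to $0$ as $k\to\infty$. If $n_k$ grows quickly enough, the sets $B_{k,n_k}$ are asymptotically invariant and eventually have measure in $[\frac14,\frac12]$. This contradicts the strong ergodicity of $\beta$. \hfill$\blacksquare$

\medskip
We now construct actions satisfying the criterion. Chacon's transformation $T$ is weakly mixing, and its only ergodic self-joinings are the product measure and the measures carried by the graphs of the powers $T^k$, $k\in\mathbb Z$ \cite{JRS80}. Nothing else about it will be needed.

\begin{lemma}\label{chacon}
Let a group $G$ act freely on $(X,\mu)$, with orbit equivalence relation $\mathcal R\subset X\times X$. Suppose that $t\in G$ acts as a transformation isomorphic to Chacon's. Let $\lambda\in J$ be $t$-invariant.
\begin{enumerate}
\item If $\lambda(\mathcal R)=0$, then $\lambda=\mu\otimes\mu$.
\item If $\lambda(\mathcal R)=1$, then $x'\in\langle t\rangle x$ for $\lambda$-almost every $(x,x')$.
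\item If $G=\F_r$ and $t=a_1$, then the action has minimal self-joinings.
\end{enumerate}
\end{lemma}

{\it Proof.} By the ergodic decomposition for $t$, the measure $\lambda$ is a convex combination of $\mu\otimes\mu$ and the graph measures of the powers of $t$. The first gives $\mathcal R$ measure $0$ and the others give it measure $1$. This proves (1) and (2).

For (3), let $\lambda\neq\mu\otimes\mu$ be an ergodic self-joining of the $\F_r$-action. As $\mathcal R$ is invariant, $\lambda(\mathcal R)=1$. Apply (2) to both $(x,x')$ and $(a_2x,a_2x')$. For $\lambda$-almost every $(x,x')$ we obtain $k,l\in\mathbb Z$ with $x'=a_1^kx$ and $a_2x'=a_1^la_2x$. Freeness gives $a_2a_1^k=a_1^la_2$, so $k=0$ and $\lambda=\Delta$. The action is ergodic, so the ergodic components of any self-joining are self-joinings. This proves (3). \hfill$\blacksquare$

\begin{lemma}\label{msj}
The actions with minimal self-joinings form a $G_\delta$ subset of $\FR$ in the weak topology. Each of them is weakly mixing, and any factor map from it onto an atomless action is an isomorphism.
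\end{lemma}

{\it Proof.} The set of pairs $(\alpha,\lambda)\in\FR\times J$ such that $\lambda$ is $\alpha$-invariant is closed, because
$$|\lambda(A\times B)-\lambda(A'\times B')|\leq\mu(A\triangle A')+\mu(B\triangle B')\quad\text{for all }\lambda\in J.$$
The complement in $J$ of the segment joining $\Delta$ to $\mu\otimes\mu$ is a countable union of compact sets $J_k$. For each $k$, the actions having a self-joining in $J_k$ form a closed set. The first assertion follows.

If $\alpha$ has minimal self-joinings, then $\mu\otimes\mu$ is its only self-joining that is absolutely continuous with respect to $\mu\otimes\mu$. A non-trivial invariant set $A$ would give another one, namely $\mu(A)^{-1}\mu|_A\otimes\mu|_A+\mu(A^c)^{-1}\mu|_{A^c}\otimes\mu|_{A^c}$. So $\alpha$ is ergodic. The normalized restriction of $\mu\otimes\mu$ to a non-null invariant set is then a self-joining, and hence that set is conull. So $\alpha$ is weakly mixing.

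Finally, the relatively independent self-joining over an atomless factor is singular with respect to $\mu\otimes\mu$. It therefore equals $\Delta$, which means that the factor map is an isomorphism. \hfill$\blacksquare$

\medskip
The next two lemmas carry out the perturbation. The first one does not change the orbits.

\begin{lemma}\label{fullgroup}
Let $\alpha\in\FR$ be such that every $\alpha(a_i)$ is ergodic, and let $\delta>0$. Then there is $\alpha'\in\FR$ with the same orbits as $\alpha$ such that $d(\alpha,\alpha')<\delta$, every $\alpha'(a_i)$ is isomorphic to Chacon's transformation, and $\alpha'$ has an $I$-sequence.
\end{lemma}

{\it Proof.} Let $\mathcal R_i$ be the orbit equivalence relation of $\alpha(a_i)$. Its full group $[\mathcal R_i]$ is Polish in the uniform topology. By Dye's theorem, $\mathcal R_i$ is generated by a transformation $T_i$ isomorphic to Chacon's.

For $S=(S_i)\in H:=\prod_i[\mathcal R_i]$, define an action by $\alpha_S(a_i)=S_iT_iS_i^{-1}$. This transformation also generates $\mathcal R_i$. At each point, a non-zero power of $\alpha_S(a_i)$ thus agrees with a non-zero power of $\alpha(a_i)$. It follows that $\alpha_S$ is free and has the same orbits as $\alpha$.

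The $[\mathcal R_i]$-conjugates of $T_i$ are uniformly dense among the aperiodic elements of $[\mathcal R_i]$, as one sees by matching two Rokhlin towers \cite[Section 3]{Ke10}. Hence the open set $\{S\mid d(\alpha,\alpha_S)<\delta\}$ is non-empty.

Let $H_k$ be the open set of those $S$ for which some set $A$ satisfies
\begin{equation}\label{trap}
0<\mu(A)<1/k\qquad\text{and}\qquad\mu(\alpha_S(a_i)A\triangle A)<\mu(A)/k\quad\text{for all }i.
\end{equation}
We claim that $H_k$ is dense. Fix $S\in H$ and $0<s<1/k$. For each $i$, let $A_i$ be a Rokhlin tower for $\alpha_S(a_i)$ of height $2k+1$ and total measure $s$. Then $\mu(\alpha_S(a_i)A_i\triangle A_i)<s/k$. By ergodicity there is $V_i\in[\mathcal R_i]$, supported in $A_i\cup A_1$, with $V_iA_i=A_1$. The tuple $(V_iS_i)$ lies in $H_k$, as witnessed by $A_1$, and is within $2s$ of $S$. This proves the claim.

By Baire's theorem there is $S\in\bigcap_kH_k$ with $d(\alpha,\alpha_S)<\delta$. Take $\alpha'=\alpha_S$. \hfill$\blacksquare$

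\begin{lemma}\label{dense}
The strongly ergodic actions in which every generator $a_i$ acts ergodically are uniformly dense in $\FR$.
\end{lemma}

{\it Proof.} Fix $\alpha\in\FR$ and $\delta>0$, and write $a_i$ for $\alpha(a_i)$. Since the $a_i$ are aperiodic, there is a set $E$ with $\mu(E)<\delta$ that meets almost every orbit of each $a_i$. Let $b_i$ be the first return map of $a_i$ to $E$.

Choose an action of $\F_r$ on $E$, isomorphic to a Bernoulli shift, with generators $U_1,\dots,U_r$. After conjugating it by a generic automorphism of $E$, we may assume that it is freely independent from $\alpha$ in the following sense. Every non-empty word that alternates between non-trivial elements of $\langle U_1,\dots,U_r\rangle$ and partial maps $\alpha(\gamma)|_{E\cap\gamma^{-1}E}$, $\gamma\neq e$, has a null set of fixed points. This is T\"ornquist's category lemma \cite{To06}, in the form given in \cite[Theorem 2.4]{PV10}.

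Define $a_i'=a_ib_i^{-1}U_i$ on $E$ and $a_i'=a_i$ off $E$. This gives an action $\alpha'$ with $d(\alpha,\alpha')<\delta$. To picture it, cut each $a_i$-orbit into finite segments, each ending at its unique point of $E$. Then $a_i'$ runs along each segment, and passes from the segment ending at $x$ to the segment ending at $U_ix$. Thus $E$ meets almost every $a_i'$-orbit and the first return map is $U_i$. In particular, $a_i'$ is ergodic.

An asymptotically invariant sequence for $\alpha'$ is asymptotically invariant under the full group of $\alpha'$, and hence under the $U_i$. The Bernoulli shift is strongly ergodic, so the sequence is asymptotically trivial on $E$. The translates of $E$ cover $X$, so it is asymptotically trivial. Thus $\alpha'$ is strongly ergodic.

It remains to prove that $\alpha'$ is free. Each $a_i'$ is aperiodic, so it suffices to consider a word which, read cyclically, is a product of at least two syllables $(a_i')^k$, $k\neq0$, with adjacent syllables involving different generators. By the description above, at any given point a syllable $(a_i')^k$ acts either as $a_i^k$, or as $a_i^qU_i^ma_i^p$ with $m\neq0$ and $p,q\in\mathbb Z$.

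Make these substitutions along the closed path traced by a fixed point of the word. Between cyclically consecutive letters $U_i^m$ and $U_j^{m'}$ stands a reduced word in $a_1,\dots,a_r$, which can be empty only if $i\neq j$. After merging adjacent $U$-letters, the closed path is labelled by a non-trivial word in the $a_i$, a non-trivial word in the $U_i$, or a cyclically alternating word. There are countably many such words, and each has a null set of fixed points. \hfill$\blacksquare$

\medskip
{\it Proof of Theorem \ref{main}.} Let $\mathcal G_0\subset\FR$ be the set of actions that have minimal self-joinings and an $I$-sequence. For each $k$, the existence of a set as in \eqref{trap} is a weakly open condition on the action. By Lemma \ref{msj}, $\mathcal G_0$ is therefore a $G_\delta$ in the weak topology, and hence in the finer uniform topology. Define
$$h(\alpha)=\inf_{A\subset X}\Big(|\mu(A)-\tfrac12|+\sum_{i=1}^r\mu(\alpha(a_i)A\triangle A)\Big).$$
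This function is continuous for the metric $d$. By the Jones--Schmidt theorem, an ergodic action is strongly ergodic if and only if $h(\alpha)>0$. Hence
$$\mathcal G=\mathcal G_0\cap\{h>0\}$$
is a uniform $G_\delta$, and it consists exactly of the strongly ergodic members of $\mathcal G_0$.

To see that $\mathcal G$ is dense, perturb a given action by Lemma \ref{dense} and then by Lemma \ref{fullgroup}. The second step preserves the orbits, and therefore strong ergodicity. The resulting action has an $I$-sequence, and it has minimal self-joinings by Lemma \ref{chacon}(3).

Every $\alpha\in\mathcal G$ is weakly mixing by Lemma \ref{msj}, and wc-rigid by Theorem \ref{criterion}. If $\alpha,\alpha'\in\mathcal G$ and $\alpha\prec\alpha'$, then $\alpha$ is a factor of $\alpha'$. By Lemma \ref{msj}, the factor map is an isomorphism. \hfill$\blacksquare$

\medskip
{\it Proof of Corollary \ref{classes}.} The topology of $\mathcal W$ is that of Hausdorff convergence, for every $k$ and every finite $F\subset\F_r$, of the closures of the sets of arrays $(\mu(\gamma A_i\cap A_j))_{\gamma\in F,\ i,j\leq k}$. It follows directly that the quotient map $\alpha\mapsto[\alpha]$ is continuous for the uniform topology, and that $h$ descends to a continuous function on $\mathcal W$.

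For a weakly open set $V\subset\FR$, put $V^*=\{[\alpha]\mid\alpha\in V\}$. The proof of \cite[Proposition 10.1]{Ke10} shows that if $[\beta_n]\to[\alpha]$, then suitable conjugates of the $\beta_n$ converge weakly to $\alpha$. Hence $V^*$ is open, and $[\beta]\in V^*$ if and only if $V$ contains a conjugate of $\beta$.

Let $(V_m)$ be a basis of the weak topology, and write $\mathcal G_0=\bigcap_n\mathcal U_n$ with $\mathcal U_n$ weakly open. Every $\alpha\in V_m$ is a uniform limit of actions $\alpha_j\in\mathcal G$. These eventually lie in $V_m\cap\mathcal U_n$, and $[\alpha_j]\to[\alpha]$. Thus $(V_m\cap\mathcal U_n)^*$ is dense in $V_m^*$, and
$$O_{m,n}=(V_m\cap\mathcal U_n)^*\cup\big(\mathcal W\setminus\overline{V_m^*}\big)$$
is open and dense in $\mathcal W$. So is $\{h>0\}$. Let $\mathfrak c$ belong to all of these sets.

Let $K$ be the weak closure of $\mathfrak c$ in $\FR$. An action in $K$ belongs to $\mathfrak c$ exactly when it has a conjugate in every $V_m$ that meets $K$. So $\mathfrak c$ is a dense $G_\delta$ in $K$, and is Polish. If $V_m$ meets $\mathfrak c$, then so does $V_m\cap\mathcal U_n$, because $\mathfrak c\in O_{m,n}$. Hence $\mathcal G_0\cap\mathfrak c$ is comeager in $\mathfrak c$. Since $h(\mathfrak c)>0$, this set equals $\mathcal G\cap\mathfrak c$. By Theorem \ref{main}, it is the isomorphism class of a single action $\alpha$.

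Every action in $\mathfrak c$ is strongly ergodic and weakly contains $\alpha$, so it has $\alpha$ as a factor. If $\alpha'\in\mathfrak c$ is also a factor of every member of $\mathfrak c$, then it is a factor of $\alpha$. It is then isomorphic to $\alpha$ by Lemma \ref{msj}. \hfill$\blacksquare$

\medskip
{\it Proof of Theorem \ref{oe}.} Miller and Tserunyan \cite{MT17} proved that every free ergodic action of $\F_r$ has the same orbits as a free action of $\F_r$ in which each generator acts ergodically; see also \cite{Wr26}. Apply Lemma \ref{fullgroup} to this action. The result has the original orbits, so it is strongly ergodic. By Lemma \ref{chacon}(3), it belongs to $\mathcal G$. \hfill$\blacksquare$

\medskip
For Theorem \ref{universal}, we first encode an arbitrary action in a single set.

\begin{lemma}\label{code}
Let $\Gamma$ satisfy $(*)$ and let $\sigma$ be a strongly ergodic action of $\Gamma$. Then $\sigma$ has a free strongly ergodic extension $\Gamma\act Z$ with a $D$-invariant function $P:Z\to\{0,1\}$ whose translates separate points. If $\sigma$ is weakly mixing, then so is this extension.
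\end{lemma}

{\it Proof.} Let $\Gamma\act Z_0$ be the product of $\sigma$ with a Bernoulli shift. This action is free. It is strongly ergodic because $\Gamma$ is non-amenable, and it is weakly mixing if $\sigma$ is.

Put $g_n=h^{2n}g^2h^{-2n}$ for $n\geq1$, and $L=\langle D,g_1,g_2,\dots\rangle=D*\F_\infty$. We claim that $\ell^2(\Gamma/L)$ has no almost invariant vectors. Let $q:\Gamma\to\F(a,b)$ be the retraction that kills $\Lambda$. Then $q(L)\subset q(\langle g^2,h^2\rangle)$. The latter group has infinite index in $\F(a,b)$, since either $q(\langle g,h\rangle)$ is cyclic or $q$ is injective on $\langle g,h\rangle$. A finitely generated subgroup of infinite index in $\F_2$ is not co-amenable, and the claim follows.

Choose Borel sets $B_n\subset Z_0$ that separate points. Let $Z$ consist of the pairs $(z_0,x)\in Z_0\times(\mathbb Z/2)^{\Gamma/D}$ such that
\begin{equation}\label{difference}
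x(\gamma g_nD)-x(\gamma D)=1_{B_n}(\gamma^{-1}z_0)\qquad\text{for all }\gamma\in\Gamma,\ n\geq1.
\end{equation}
This set is invariant under the diagonal action, where $\Gamma$ shifts $x$.

Consider the graph on $\Gamma/D$ with one edge from $\gamma D$ to $\gamma g_nD$ for each pair $(\gamma,n)$. Its components are indexed by $\Gamma/L$, and each is a copy of the Bass--Serre tree of $D*\F_\infty$. Given $z_0$, a solution of \eqref{difference} is therefore obtained by freely choosing its value at one vertex of each component. Choosing these values uniformly and independently defines an invariant measure on $Z$. The function $P(z_0,x)=x(D)$ is $D$-invariant. Its translates determine $x$, and then $z_0$ by \eqref{difference}.

In the resulting coordinates $Z=Z_0\times(\mathbb Z/2)^{\Gamma/L}$, an element $\gamma$ acts on the second factor by the shift followed by a translation depending on $z_0$. Let $\chi_F$ be the character indexed by a finite set $F\subset\Gamma/L$. Then $\gamma$ maps $L^2(Z_0)\chi_F$ onto $L^2(Z_0)\chi_{\gamma F}$. For $\xi=\sum_{F\neq\emptyset}\xi_F\chi_F$, define $u_\xi\in\ell^2(\Gamma/L)$ by
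$$u_\xi(i)=\Big(\sum_{F\ni i}\|\xi_F\|^2/|F|\Big)^{1/2}.$$
The map $\xi\mapsto u_\xi$ is equivariant, norm preserving and $1$-Lipschitz. By the claim, $L^2(Z)\ominus L^2(Z_0)$ has no almost invariant vectors. Hence strong ergodicity passes from $Z_0$ to $Z$. The same argument applies to the extension $Z\times Z\to Z_0\times Z_0$, using two copies of $\Gamma/L$, and shows that weak mixing passes to $Z$ as well. \hfill$\blacksquare$

\medskip
{\it Proof of Theorem \ref{universal}.} We first treat groups satisfying $(*)$, and then pass to finite index overgroups.

{\bf Case 1: $\Gamma$ satisfies $(*)$.} Take $Z$ and $P$ from Lemma \ref{code}. Since $\F(a,b)$ is non-amenable, there is $c>0$ such that $\max(\|a\xi-\xi\|,\|b\xi-\xi\|)\geq c\|\xi\|$ in every multiple of its regular representation. Fix $0<\delta<c^2/16$.

Let $\omega_0$ be a Bernoulli shift of $\F_3=\F(t,u_0,u_1)$ on a space $(W,\eta)$. By Lemma \ref{fullgroup}, there is a free action $\omega$ on $W$, with $d(\omega,\omega_0)<\delta$, which has an $I$-sequence $(A_k')$ and in which $t$ acts as Chacon's transformation. Using $\omega$, define an action $\alpha$ of $\Gamma$ on $X=Z\times W$ by
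$$\ell(z,w)=(\ell z,w)\quad(\ell\in\Lambda),\qquad a(z,w)=(az,tw),\qquad b(z,w)=(bz,u_{P(z)}w).$$
The defining relations of $\Gamma$ hold because $P$ is $D$-invariant. The action $\alpha$ is a free extension of $\sigma$, and $A_k=Z\times A_k'$ is an $I$-sequence for it.

Since $t$ is weakly mixing, every $a$-invariant function on $X$ depends only on $z$. Thus $\alpha$ is ergodic. The same reasoning on $X\times X$ shows that $\alpha$ is weakly mixing if $\Gamma\act Z$ is.

We next prove that $\alpha$ is strongly ergodic. Define $\alpha_0$ by the same formulas, using $\omega_0$. Under $\omega_0$ we have $L_0^2(W)=\ell^2(\F_3)\otimes\mathcal H$ for some Hilbert space $\mathcal H$. Let $p:\F_3\to\F(a,b)$ send $t$ to $a$ and both $u_0,u_1$ to $b$. Then
$$L^2(X)\ominus L^2(Z)=\bigoplus_{\gamma\in\F(a,b)}L^2(Z)\otimes\ell^2(p^{-1}(\gamma))\otimes\mathcal H,$$
and $\alpha_0$ restricted to $\F(a,b)$ permutes these summands by left translation. This representation is therefore a multiple of the regular one.

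If $\alpha$ were not strongly ergodic, it would have asymptotically invariant sets $E_n$ of measure $\frac12$. The functions $\mathbb E(1_{E_n}|Z)$ converge to $\frac12$, by the strong ergodicity of $Z$. So the functions $f_n=1_{E_n}-\mathbb E(1_{E_n}|Z)$ are asymptotically $\alpha$-invariant, with $|f_n|\leq1$ and $\|f_n\|_2\to\frac12$. For $s\in\{a,b\}$, the maps $\alpha(s)$ and $\alpha_0(s)$ agree off a set of measure less than $\delta$. Hence
$$c\|f_n\|_2\leq\max_{s\in\{a,b\}}\|\alpha_0(s)f_n-f_n\|_2\leq2\sqrt\delta+o(1).$$
This contradicts the choice of $\delta$.

Now let $\lambda$ be an ergodic self-joining of $\alpha$. Its projection $\lambda_W$ to $W\times W$ is $t$-invariant. The set of pairs $((z,w),(z',w'))$ with $w'\in\F_3w$ is $\Gamma$-invariant, so it is null or conull.

If it is null, then $\lambda_W=\eta\otimes\eta$ by Lemma \ref{chacon}(1), and $\lambda(A_k\times A_k)=\mu(A_k)^2$. If it is conull, apply Lemma \ref{chacon}(2) to a typical pair and to its image under $b$. We obtain $k,l\in\mathbb Z$ with
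$$w'=t^kw\qquad\text{and}\qquad u_{P(z')}w'=t^lu_{P(z)}w.$$
By freeness, $u_{P(z')}t^k=t^lu_{P(z)}$ in $\F_3$. This forces $k=0$ and $P(z)=P(z')$. Since $\lambda$ is invariant, $P(\gamma z)=P(\gamma z')$ for all $\gamma$, almost surely. Therefore $z=z'$ and $w=w'$, that is, $\lambda=\Delta$. By Theorem \ref{criterion}, $\alpha$ is wc-rigid.

{\bf Case 2: a subgroup $\Gamma_0$ of finite index $m$ satisfies $(*)$.} The restriction of $\sigma$ to $\Gamma_0$ has finitely many ergodic components. Let $\sigma_0$ be one of them. It is strongly ergodic. Otherwise it would have asymptotically invariant sets of a fixed measure less than $1/(2m)$, and the unions of their translates by coset representatives would contradict the strong ergodicity of $\sigma$.

By Case 1 there is a free wc-rigid action $\Gamma_0\act^{\alpha_0}X_0$ with a factor map $\pi$ onto $\sigma_0$. Let $\alpha$ be the induced action on $\Gamma\times_{\Gamma_0}X_0$. It is free, and it is strongly ergodic because induction from a finite index subgroup preserves and reflects this property. The map $[\gamma,x]\mapsto\gamma\pi(x)$ is equivariant. Its image measure is invariant and absolutely continuous, so by ergodicity it is a factor map onto $\sigma$.

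Suppose that $\Gamma\act^\beta Y$ is strongly ergodic and that $\theta_n:Y\to\Gamma\times_{\Gamma_0}X_0$ is asymptotically equivariant. Apply \cite[Lemma 2.6]{ITD16} to the finite factor $\Gamma/\Gamma_0$. Along a subsequence, the sets $\theta_n^{-1}(X_0)$ converge to a $\Gamma_0$-invariant set $Y_0$ such that $\beta$ is induced from $\Gamma_0\act Y_0$. This last action is strongly ergodic and weakly contains $\alpha_0$, so it has $\alpha_0$ as a factor. Inducing the factor map shows that $\alpha$ is a factor of $\beta$. \hfill$\blacksquare$

\medskip
{\it Remark.} We verify the examples of $(*)$ from the introduction. For $\F_2*\Lambda$, take $C$ and $D$ trivial. For a closed orientable hyperbolic surface, cut along two disjoint simple closed curves with connected complement. Every lattice in $PSL_2(\mathbb R)$ has a finite index subgroup of one of these two kinds.

A closed hyperbolic $3$-manifold has an orientable finite cover whose fundamental group maps onto $\F_2$ \cite{Ag13}. This cover contains two disjoint, connected, two-sided incompressible surfaces with connected complement, and we cut along them. The group $D$ lies in the kernel of a surjection onto $\F_2$, so it is not a virtual fiber. Hence it is quasi-Fuchsian \cite{Bon86}.

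In both geometric cases, there is a non-empty open set $O$ in the sphere at infinity that is disjoint from all its non-trivial $D$-translates. Take two hyperbolic elements of $\Gamma$ with four distinct fixed points in $O$. By ping-pong, sufficiently high powers $g,h$ of these satisfy $\langle D,g,h\rangle=D*\F(g,h)$.

\medskip
{\it Proof of Theorem \ref{sharp}.} (1) Let $\kappa$ be the Koopman representation of $\alpha$ on $L^2_0(X)$. Since $\kappa\otimes\bar\kappa$ has no almost invariant vectors, neither does $\kappa\otimes\tau$, for any unitary representation $\tau$ \cite[Lemma 3.2]{Po08}. Taking direct sums, we find $C\geq1$ such that
\begin{equation}\label{stable}
\|\xi\|\leq C\max_i\|(\kappa\otimes\tau)(a_i)\xi-\xi\|\qquad\text{for all }\tau\text{ and }\xi.
\end{equation}
Fix an integer $M\geq16C^2$ and an aperiodic transformation $S$ of $(X,\mu)$.

By Alpern's theorem \cite{Al79}, for any aperiodic transformation the space is the disjoint union of two towers of heights $n$ and $n+1$, each of measure $\frac12$. Matching these towers for $S$ and for $\alpha(a_1)$ gives a conjugate $S_n$ of $S$ that agrees with $\alpha(a_1)$ off the union $E_n$ of the two top levels. The sets $S_n^{-j}E_n$, $0\leq j<n$, are disjoint. Let $\alpha_n$ be obtained from $\alpha$ by replacing $\alpha(a_1)$ with $S_n$, and let $\kappa_n$ be its Koopman representation on $L^2_0(X)$.

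Let $n\geq M$. View a vector $\xi$ of $\kappa_n\otimes\tau$ as a vector valued function on $X$, and put $\varepsilon=\max_i\|(\kappa_n\otimes\tau)(a_i)\xi-\xi\|$. For some $j<M$, the restriction of $\xi$ to $S_n^{-j}E_n$ has norm at most $M^{-1/2}\|\xi\|$. Therefore $\|1_{E_n}\xi\|\leq M^{-1/2}\|\xi\|+M\varepsilon$. The vectors $(\kappa\otimes\tau)(a_1)\xi$ and $(\kappa_n\otimes\tau)(a_1)\xi$ differ by at most $2\|1_{E_n}\xi\|$. Now \eqref{stable} gives
$$\|\xi\|\leq2C(2M+1)\varepsilon,$$
uniformly in $n\geq M$ and $\tau$.

The Koopman representation of $\beta_S=\prod_{n\geq M}\alpha_n$ on mean zero functions is a direct sum of representations of the form $\kappa_n\otimes\tau$. So $\beta_S$ has spectral gap, and is strongly ergodic. It weakly contains $\alpha$, because $d(\alpha_n,\alpha)\leq1/n$.

The transformation $\beta_S(a_1)$ is isomorphic to $S\times S\times\cdots$. It is weakly mixing if $S$ is a Bernoulli shift, and it has pure point spectrum if $S$ is an odometer. The transformation $\alpha(a_1)$ cannot be a factor of both. Thus $\alpha$ is not wc-rigid.

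(2) Suppose that $\alpha$ is weakly contained in a strongly ergodic action $\beta$ but is not a factor of it. By Lemma \ref{alternative}, there are asymptotically equivariant maps with $\lambda_{m,n}\to\mu\otimes\mu$ as $m,n\to\infty$, $m\neq n$. For $f\in L^2_0(X)$, the functions $f\circ\theta_n$ are asymptotically orthogonal, so they tend weakly to $0$.

Given $N$, we can therefore choose large indices $n_1<\dots<n_N$, one after another, so that $(\theta_{n_1},\dots,\theta_{n_N})_*\nu$ is as close as we wish to $\mu^{\otimes N}$ on any given finite family of rectangles. Hence $\alpha^N\prec\beta$ for every $N$. It follows that $(\alpha\times\alpha)^{\mathbb N}$ is weakly contained in $\beta$, and so is strongly ergodic.

Since $\alpha\times\alpha$ does not have spectral gap, there are real valued, almost invariant unit vectors $\xi_k\in L^2_0(X\times X)$. Put
$$B_{k,N}=\Big\{(y_j)\in(X\times X)^{\mathbb N}\ \Big|\ \sum_{j\leq N}\xi_k(y_j)>0\Big\}.$$
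By the central limit theorem, as $N\to\infty$ the measure of $B_{k,N}$ tends to $\frac12$, and the measure of $\gamma B_{k,N}\triangle B_{k,N}$ tends to $\pi^{-1}\arccos\langle\gamma\xi_k,\xi_k\rangle$. A diagonal sequence of these sets contradicts strong ergodicity. \hfill$\blacksquare$

\begin{thebibliography}{ITD16}

\bibitem[AE11]{AE11} M. Ab\'ert and G. Elek, {\it The space of actions, partition metric and combinatorial rigidity}, Groups Geom. Dyn. {\bf 20} (2026), 1--20; arXiv:1108.2147.

\bibitem[AE12]{AE12} M. Ab\'ert and G. Elek, {\it Dynamical properties of profinite actions}, Ergodic Theory Dynam. Systems {\bf 32} (2012), 1805--1835.

\bibitem[AW13]{AW13} M. Ab\'ert and B. Weiss, {\it Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems {\bf 33} (2013), 323--333.

\bibitem[Ag13]{Ag13} I. Agol, {\it The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. {\bf 18} (2013), 1045--1087.

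\bibitem[Al79]{Al79} S. Alpern, {\it Generic properties of measure preserving homeomorphisms}, in Ergodic Theory, Lecture Notes in Math. {\bf 729}, Springer, 1979, 16--27.

\bibitem[Bon86]{Bon86} F. Bonahon, {\it Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. {\bf 124} (1986), 71--158.

\bibitem[Bo16]{Bo16} L. Bowen, {\it Zero entropy is generic}, Entropy {\bf 18} (2016), Paper 220.

\bibitem[BT18]{BT18} L. Bowen and R. Tucker-Drob, {\it The space of stable weak equivalence classes of measure-preserving actions}, arXiv:1705.03528.

\bibitem[Bu15]{Bu15} P. Burton, {\it Topology and convexity in the space of actions modulo weak equivalence}, arXiv:1501.04079.

\bibitem[BK20]{BK20} P. Burton and A. Kechris, {\it Weak containment of measure-preserving group actions}, Ergodic Theory Dynam. Systems {\bf 40} (2020), 2681--2733.

\bibitem[FW04]{FW04} M. Foreman and B. Weiss, {\it An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. {\bf 6} (2004), 277--292.

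\bibitem[HK05]{HK05} G. Hjorth and A. Kechris, {\it Rigidity theorems for actions of product groups and countable Borel equivalence relations}, Mem. Amer. Math. Soc. {\bf 177} (2005), no. 833.

\bibitem[IT21]{IT21} T. Ibarluc\'ia and T. Tsankov, {\it A model-theoretic approach to rigidity of strongly ergodic, distal actions}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021); arXiv:1808.00341.

\bibitem[ITD16]{ITD16} A. Ioana and R. Tucker-Drob, {\it Weak containment rigidity for distal actions}, Adv. Math. {\bf 302} (2016), 309--322.

\bibitem[JS87]{JS87} V. Jones and K. Schmidt, {\it Asymptotically invariant sequences and approximate finiteness}, Amer. J. Math. {\bf 109} (1987), 91--114.

\bibitem[JRS80]{JRS80} A. del Junco, M. Rahe and L. Swanson, {\it Chacon's automorphism has minimal self-joinings}, J. Analyse Math. {\bf 37} (1980), 276--284.

\bibitem[Ke10]{Ke10} A. Kechris, {\it Global aspects of ergodic group actions}, Math. Surveys Monogr. {\bf 160}, Amer. Math. Soc., 2010.

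\bibitem[MT17]{MT17} B. Miller and A. Tserunyan, {\it Edge sliding and ergodic hyperfinite decomposition}, preprint, 2017.

\bibitem[OW87]{OW87} D. Ornstein and B. Weiss, {\it Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. {\bf 48} (1987), 1--141.

\bibitem[Po08]{Po08} S. Popa, {\it On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. {\bf 21} (2008), 981--1000.

\bibitem[PV10]{PV10} S. Popa and S. Vaes, {\it Actions of $\F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group}, J. Amer. Math. Soc. {\bf 23} (2010), 383--403.

\bibitem[Ru79]{Ru79} D. Rudolph, {\it An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. {\bf 35} (1979), 97--122.

\bibitem[Sc81]{Sc81} K. Schmidt, {\it Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions}, Ergodic Theory Dynam. Systems {\bf 1} (1981), 223--236.

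\bibitem[T\"o06]{To06} A. T\"ornquist, {\it Orbit equivalence and actions of $\F_n$}, J. Symbolic Logic {\bf 71} (2006), 265--282.

\bibitem[TD15]{TD15} R. Tucker-Drob, {\it Weak equivalence and non-classifiability of measure preserving actions}, Ergodic Theory Dynam. Systems {\bf 35} (2015), 293--336.

\bibitem[Wr26]{Wr26} K. Wr\'obel, {\it Orbit equivalence and total weak mixing of free group actions}, arXiv:2608.20165.

\end{thebibliography}

\end{document}
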